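\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\C}{\mathbb C}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\div{{\rm div\,}}
\def\dist{{\rm dist}}
\def\loc{{\rm loc}}
\def\eps{\epsilon}

\begin{document}

\title{Commutators, unique continuation,\\
and the inverse problem for\\ complex conductivities in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract.
For the planar conductivity equation with a complex scalar coefficient, we show that unique continuation holds in the class $C^{1/2}$ and fails in every lower H\"older class. We construct distinct bounded measurable complex conductivities, of arbitrarily small argument, with the same Dirichlet-to-Neumann map. Thus the theorem of Astala and P\"aiv\"arinta does not extend to complex coefficients.

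\section{Introduction}

The subject of this paper is the equation
\begin{equation}
\label{cond}
\div(\gamma\nabla u)=0
\end{equation}
in a plane domain $\Omega$, with a complex scalar coefficient $\gamma$. It describes the potential of an alternating current. We call $\gamma$ a {\it conductivity} if it is measurable and takes values in a compact subset of the half-plane $\Re\gamma>0$. Solutions are complex valued functions in $W^{1,2}_\loc$, and the dot product is always bilinear. If $\Omega$ is a bounded Lipschitz domain, the Dirichlet-to-Neumann map is given by
\[
\langle\Lambda_\gamma u|_{\partial\Omega},\phi|_{\partial\Omega}\rangle
=\int_\Omega\gamma\nabla u\cdot\nabla\phi,
\]
where $u,\phi\in W^{1,2}(\Omega)$ and $u$ is a solution.

For real $\gamma$, two basic facts hold without any smoothness. Solutions have the unique continuation property (see \cite{AM}), and $\Lambda_\gamma$ determines $\gamma$. The latter is the answer of Astala and P\"aiv\"arinta \cite{AP} to Calder\'on's question \cite{C} in the plane. Both facts rest on quasiconformal mappings, which are not available for complex $\gamma$. In the complex case, the general results known to us require a full derivative of $\gamma$. Unique continuation for $\gamma\in W^{1,p}$, $p>2$, follows from the similarity principle \cite{FHS}. Uniqueness in the inverse problem was proved by Francini \cite{F} for smooth $\gamma$ with small imaginary part, by Bukhgeim \cite{B} without the smallness, and by Lakshtanov, Tejero, and Vainberg \cite{LTV} for Lipschitz $\gamma$. To our knowledge, it has been open whether either fact holds for bounded measurable complex conductivities.

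We show that both fail, even if $|\arg\gamma|$ is arbitrarily small. For unique continuation we find the exact threshold: it holds for $\gamma\in C^{1/2}$, and it fails for a coefficient that belongs to $C^\alpha$ for all $\alpha<1/2$.

We work with a first order system. Locally, $u$ solves \eqref{cond} if and only if there is a complex function $v$ with
\begin{equation}
\label{CR}
\partial_2v=\gamma\,\partial_1u,\qquad \partial_1v=-\gamma\,\partial_2u.
\end{equation}
In terms of $F=u+iv$, $G=u-iv$, and $\nu=(1-\gamma)/(1+\gamma)$, this reads
\begin{equation}
\label{FG}
F_{\bar z}=\nu G_{\bar z},\qquad G_z=\nu F_z.
\end{equation}
Hence the vector $f=(F,\bar G)$ satisfies
\begin{equation}
\label{sys}
f_{\bar z}=A\bar f_{\bar z},\qquad \|A\|_\infty<1,
\end{equation}
where $A$ has zeros on the diagonal and $\nu,\bar\nu$ off the diagonal.

Our proof of unique continuation borrows a step from the method by which Tumanov \cite{T} obtained boundary regularity for \eqref{sys}. Let $S$ be the Beurling transform, so $S\bar\partial=\partial$. One writes \eqref{sys} as an integral equation, moves $A$ across $S$, and uses $S\bar S=I$. For $f$ with compact support and $h=f_{\bar z}-A\bar f_{\bar z}$, the outcome is
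\begin{equation}
\label{key}
f_z-A\bar f_z=Sh+[S,A]\bar f_{\bar z}.
\end{equation}
The left side can be inverted pointwise, and the commutator is smoothing. We likewise move $A$ across $\bar\partial$, in a Carleman estimate with a large parameter $\tau$. In a norm with a Carleman weight, $S$ loses a factor $\tau^{1/2}$, while the commutator with $A\in C^\alpha$ gains $\tau^{-\alpha}$. This gives unique continuation at $\alpha=1/2$. The counterexamples exploit oscillating coefficients. When $\nu$ oscillates at the sum of the frequencies of $F$ and $G$, it passes a solution from one frequency to a higher one. Below $1/2$ it can do so infinitely often within a finite distance. For bounded measurable $\gamma$ we can remove even the lowest frequency. This is what destroys uniqueness in the inverse problem.

Passing to higher and higher frequencies is the idea of Pli\'s \cite{P} and Miller \cite{Mi}. For $\C^2$-valued maps with $|f_{\bar z}|\le\eps|f_z|$ it was used by Rosay \cite{R} and by Coffman and Pan \cite{CP}. In those examples the matrix coefficient is unrestricted, whereas we have only one scalar function at our disposal. Rosay also proved that a pseudoholomorphic curve for a $C^{1/2}$ structure is constant if it is constant on an open set. We use convex integration \cite{MS}, which was applied to real isotropic equations in \cite{AFS}. Daud\'e, Kamran, and Nicoleau \cite{DKN} derived nonuniqueness with partial data from Miller's example by means of a conformal factor, and our last step is a variant of theirs. The closest result is the recent example \cite{O} of nonuniqueness for real bounded measurable scalar conductivities in three dimensions, which prompted us to look for a planar one. We do not use it. We have seen only its statement, and we claim no priority for the general plan of Sections 4 and 5.

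Section 2 contains the weighted commutator estimate and the proof of unique continuation for $C^{1/2}$ coefficients. Section 3 shows that the exponent is sharp. In Section 4 we construct a bounded conductivity in an annulus that reduces the field of a dipole to zero. In Section 5 we use it to prove nonuniqueness in the inverse problem (Theorem \ref{Main}).

\section{Commutators with exponential weights}

We say that $f$ has a zero of infinite order at $z_0$ if $\int_{|z-z_0|<\rho}|f|^2=O(\rho^N)$ as $\rho\to0$, for every $N$.

\begin{thm}
\label{UCP}
Let $\Omega\subset\C$ be a domain.
\begin{itemize}
\item[(i)] Let $A\in C^{1/2}(\Omega)$ be an $m\times m$ matrix function, $\|A\|_\infty<1$. If a solution $f\in W^{1,2}_\loc(\Omega)$ of \eqref{sys} has a zero of infinite order, then $f\equiv0$.
\item[(ii)] The same holds for solutions of \eqref{cond} with a conductivity $\gamma\in C^{1/2}(\Omega)$.
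\end{itemize}
\end{thm}

The two lemmas below are weighted analogues of the two ingredients of \eqref{key}. Put $r=|z|$ and $\varphi=-\log r+r^{1/2}$. For $\tau\ge1$ define
\[
\|g\|_\tau=\|e^{\tau\varphi}g\|_{L^2},\qquad
N_\tau(g)=\tau^{1/2}\|r^{-3/4}g\|_\tau+\tau^{-1/2}\|r^{1/4}\nabla g\|_\tau.
\]

\begin{lemma}
\label{isom}
If $g\in W^{1,2}$ has compact support in $0<r<1$, then $N_\tau(g)\le C\|g_{\bar z}\|_\tau$ with an absolute constant $C$.
\end{lemma}
\proof
Let $P=\bar\partial-\tau\varphi_{\bar z}$. Then $P^*=-\partial-\tau\varphi_z$ and $[P^*,P]=2\tau\varphi_{z\bar z}=\tau r^{-3/2}/8$. Applying this to $e^{\tau\varphi}g$, we get
\[
\|g_{\bar z}\|_\tau^2=\|g_z+2\tau\varphi_zg\|_\tau^2+\frac\tau8\,\|r^{-3/4}g\|_\tau^2.
\]
(For $\tau=0$ this is the identity $S\bar S=I$.) It bounds the first term of $N_\tau(g)$. Since $|2\varphi_z|\le1/r$, it also gives $\|r^{1/4}g_z\|_\tau\le\|g_{\bar z}\|_\tau+\tau\|r^{-3/4}g\|_\tau$, which bounds the second.
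$\blacksquare$
\medskip

Up to a lower order term, the left side of \eqref{key} is the derivative of $f-A\bar f$. We estimate the commutator in this integrated form, after the usual smoothing of $A$ at the scale of the weight.

\begin{lemma}
\label{comm}
Let $R\le1$. Suppose $|A|\le\kappa<1$ and $|A(z)-A(z')|\le L|z-z'|^{1/2}$ in the disc $r<2R$. Then there is a matrix function $A_\tau$, smooth in $0<r<R$, such that for all $f\in W^{1,2}$ with compact support in $0<r<R$,
\[
\|\bar\partial(A_\tau\bar f)-A\bar\partial\bar f\|_\tau\le CR^{1/4}N_\tau(f),
\qquad
N_\tau(f)\le CN_\tau(f-A_\tau\bar f).
\]
The constant $C$ depends only on $\kappa$, $L$, and $m$.
\end{lemma}
\proof
Let $A_\tau(z)$ be the average of $A$ against a standard mollifier of radius $r/\tau$ centered at $z$. Then
\[
|A_\tau|\le\kappa,\qquad |A-A_\tau|\le L(r/\tau)^{1/2},\qquad
|\nabla A_\tau|\le C(\tau/r)^{1/2}.
\]
Therefore
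\[
|\bar\partial(A_\tau\bar f)-A\bar\partial\bar f|
\le Cr^{1/4}\bigl(\tau^{1/2}r^{-3/4}|f|+\tau^{-1/2}r^{1/4}|\nabla f|\bigr),
\]
which is the first estimate. For $g=f-A_\tau\bar f$ we have $(1-\kappa)|f|\le|g|$ and $(1-\kappa)|\nabla f|\le|\nabla g|+C(\tau/r)^{1/2}|f|$. This gives the second.
$\blacksquare$
\medskip

\noindent
{\bf Proof of Theorem \ref{UCP}.}
(i) Let the zero be at the origin. Let $\tilde f\in W^{1,2}$ have compact support in $0<r<R$, and let $h=\bar\partial\tilde f-A\bar\partial\overline{\tilde f}$. Apply Lemma \ref{isom} to $g=\tilde f-A_\tau\overline{\tilde f}$. By Lemma \ref{comm},
\[
N_\tau(\tilde f)\le C\|g_{\bar z}\|_\tau\le C\|h\|_\tau+CR^{1/4}N_\tau(\tilde f).
\]
Fix $R$ so small that the last term is absorbed. Take $\tilde f=\eta f$, where $\eta$ is a real cutoff supported in $\rho<r<R$ and equal to 1 for $2\rho<r<R/2$. Then $h=\eta_{\bar z}(f-A\bar f)$. Since the zero has infinite order, the part of $\|h\|_\tau$ coming from $r<2\rho$ tends to 0 with $\rho$. The function $\varphi$ decreases in $r$, so in the limit
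\[
e^{\tau\varphi(R/3)}\|f\|_{L^2(r<R/3)}\le Ce^{\tau\varphi(R/2)}\|f\|_{L^2(r<R)}.
\]
Letting $\tau\to\infty$ gives $f=0$ for $r<R/3$. The radius $R$ is uniform on compact subsets of $\Omega$, so $f\equiv0$.

(ii) Choose $v$ satisfying \eqref{CR} in any disc in $\Omega$ centered at the zero of $u$. By Caccioppoli's inequality, $\nabla u$ and $\nabla v$ have zeros of infinite order. By Poincar\'e's inequality, so does $v$, after subtracting a constant. By (i), $u=0$ in the disc, and therefore in $\Omega$.
$\blacksquare$

\section{Sharpness of the exponent}

\begin{thm}
\label{Holder}
There are a conductivity $\gamma$ that belongs to $C^\alpha(\C)$ for all $\alpha<1/2$ and a solution $u\in C^1(\C)$ of \eqref{cond}, $u\not\equiv0$, that vanishes in a half-plane.
\end{thm}

We write $z=x+it$ and consider functions periodic in $x$. One step of the construction raises the frequency of $F$ and keeps that of $G$.

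\begin{lemma}
\label{gate}
There are absolute constants $\delta_0,C>0$ with the following property. Let $k<l<k'$ be positive integers, $d=k'-k$, and $\delta=d/l\le\delta_0$. Then \eqref{FG} holds for some $C^1$ functions $F,G,\nu$ such that
\begin{align*}
(F,G)(z)&=(e^{ikz},e^{-il\bar z})&&\text{for }t\le0,\\
(F,G)(z+i/d)&=e^{-1/\delta}(e^{ik'z},e^{-il\bar z})&&\text{for }t\ge0.
\end{align*}
The coefficient $\nu$ vanishes outside the strip $0\le t\le1/d$, and in the strip
\[
|\nu|+l^{-1}|\nabla\nu|\le C\delta,\qquad
|F|+|G|+l^{-1}(|\nabla F|+|\nabla G|)\le C.
\]
\end{lemma}
\proof
We take $lz$ as the new variable. The frequencies become $p=k/l$, $1$, and $q=k'/l$, where $q-p=\delta$, and the width of the strip becomes $T=1/\delta$. If $G_{\bar z}\ne0$, then \eqref{FG} with $\nu=F_{\bar z}/G_{\bar z}$ is equivalent to
\begin{equation}
\label{quad}
F_zF_{\bar z}=G_zG_{\bar z}.
\end{equation}
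Let $\chi(t)$ be smooth, equal to 1 for $t\le1$ and to 0 for $t\ge T$, with $|\chi'|+|\chi''|\le C\delta$. Put
\[
F^0=\chi e^{ipz}+(1-\chi)e^{(q-1)T}e^{iqz},\qquad G^0=e^{-i\bar z}.
\]
We look for $F=F^0+f$ and $G=G^0+g$ in the form
\[
f=P/(ipe^{ipz}),\qquad g=Q/G^0_{\bar z},
\]
with $P$ supported in $0\le t\le1$ and $Q$ supported in $0\le t\le T$. On the support of $P$ we have $F^0=e^{ipz}$. Hence \eqref{quad} becomes
\begin{equation}
\label{PQ}
Q_z-P_{\bar z}=F^0_zF^0_{\bar z}+f_zf_{\bar z}-g_zg_{\bar z}.
\end{equation}

For a series $a=\sum a_\xi(t)e^{i\xi x}$, $\xi\in l^{-1}\mathbb Z$, with $C^1$ coefficients, define
\[
\|a\|=\sum_\xi\sup_t\bigl((1+|\xi|)|a_\xi|+|a_\xi'|\bigr).
\]
This norm dominates the $C^1$ norm, and $\|ab\|\le\|a\|\,\|b\|$. Let $X$ be the Banach space of functions $h$ supported in $0\le t\le T$ that contain only frequencies $\xi\ge2p$, with norm $\|h\|_X=\|e^{2t}h\|$. Since $(1-p)T\le1$ and $(q-1)T\le1$, we have $F^0_zF^0_{\bar z}\in X$ and $\|F^0_zF^0_{\bar z}\|_X\le C\delta$.

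We solve $Q_z-P_{\bar z}=h$ for $h\in X$ one frequency at a time. Let $h=h_\xi(t)e^{i\xi x-2t}$, $\xi\ge2p\ge1$. Put
\[
Q_\xi(t)=-2i\int_t^\infty e^{-(\xi+2)(s-t)}h_\xi(s)\,ds,\qquad
Q^0=Q_\xi(t)e^{i\xi x-2t}.
\]
Then $Q^0_z=h$. Also $Q^0=0$ for $t\ge T$, and $Q^0=Q_\xi(0)e^{i\xi\bar z}$ for $t\le0$. To remove this tail, fix a smooth function $\vartheta$ equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$, and put
\[
\psi=(i\xi)^{-1}Q_\xi(0)\,\vartheta(\xi t)\,e^{i\xi\bar z},\qquad
Q=Q^0-\psi_{\bar z},\qquad P=-\psi_z.
\]
Then $Q_z-P_{\bar z}=h$, and $P,Q$ have the required supports. The formula for $Q_\xi$ and the equation $Q_\xi'=(\xi+2)Q_\xi+2ih_\xi$ give
\[
\xi^2|Q_\xi|+\xi|Q_\xi'|+|Q_\xi''|\le C\|h\|_X.
\]
The coefficients of $e^{2t}P$ and $e^{2t}Q$ obey the same bound, because for $t\ge0$ the function $\psi$ lives in $0\le t\le1/\xi$, where each derivative costs a factor $C\xi$. Summing over $\xi$, we obtain a linear map $h\mapsto(f,g)$ with
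\[
\|e^tf\|+\|e^tg\|+\|e^t\nabla f\|+\|e^t\nabla g\|\le C\|h\|_X,
\]
where $C$ does not depend on $T$. All frequencies of $f$ and $g$ are at least $p$, so $f_zf_{\bar z}-g_zg_{\bar z}\in X$.

Thus the right side of \eqref{PQ}, as a function of $h$, is a contraction of a ball of radius $C\delta$ in $X$ if $\delta$ is small. Its fixed point gives a solution of \eqref{quad}. We have $|e^tG_{\bar z}|\ge1/2$ and $\|e^tF_{\bar z}\|\le C\delta$. Hence $|\nu|+|\nabla\nu|\le C\delta$, and it remains to return to the original variable.
$\blacksquare$
\medskip

\noindent
{\bf Proof of Theorem \ref{Holder}.}
The substitution $(F,G,\nu)(z)\mapsto(G,F,\nu)(-\bar z)$ preserves \eqref{FG}. So Lemma \ref{gate} has a mirror version, which raises the frequency of $G$. Let $k_j$ be the integer part of $j^2\log^2j$. For $j\ge j_0$, with $j_0$ large, apply the lemma and its mirror version alternately to the triples $(k_{j-1},k_j,k_{j+1})$. Here $d_j\sim4j\log^2j$ and $\delta_j\sim4/j$.

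Stack the strips one after another, multiplying the $j$-th solution by $\exp(-\sum_{i<j}1/\delta_i)$. The solutions match. Since $\sum1/d_j<\infty$, the strips accumulate at a line $t=t_\infty$. The functions $F,G$ and their gradients tend to 0 there, and we extend $F,G,\nu$ by zero. In the $j$-th strip,
\[
\|\nu\|_{C^\alpha}\le C\delta_jk_j^\alpha\le Cj^{2\alpha-1}\log^{2\alpha}j,
\]
which is bounded for $\alpha<1/2$. Since $\nu$ vanishes on the boundary of every strip, $\nu\in C^\alpha(\C)$. Also $|\nu|\le1/2$. We take $\gamma=(1-\nu)/(1+\nu)$ and $u=(F+G)/2$.
$\blacksquare$

\section{Cutting off a dipole}

Fix $0<\theta<\pi/2$, and let $\Sigma=\{\gamma\ne0:|\arg\gamma|<\theta\}$. This is an open convex cone, invariant under $\gamma\mapsto1/\gamma$. We call a function {\it even} if it is invariant under $z\mapsto\bar z$.

\begin{thm}
\label{Dipole}
There are $R_*>1$, an even conductivity $\gamma_*$, and a solution $u_*$ of \eqref{cond} with coefficient $\gamma_*$ in $\C\setminus\{0\}$ with the following properties. The function $\gamma_*$ takes finitely many values, all in $\Sigma$, and equals 1 outside the annulus $1<|z|<R_*$. Moreover,
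\[
u_*=\Re(1/z)\ \text{ for }|z|\le1,\qquad u_*=0\ \text{ for }|z|\ge R_*.
\]
\end{thm}

Lemma \ref{gate} needs neighboring frequencies with ratio close to 1, so it cannot start from a dipole. We use convex integration instead. For an open set $U$ of real matrices, let $U^{lc}$ be the smallest set containing $U$ that contains every segment whose ends belong to it and differ by a matrix of rank one. This set is open. We need the following theorem of Gromov and of M\"uller and \v Sver\'ak (\cite{MS}, Section 3).

\medskip
{\it Let $\mathcal K$ be a compact set of matrices. Let $U_1,U_2,\dots$ be uniformly bounded open sets with $U_i\subset U_{i+1}^{lc}$ and $\sup_{X\in U_i}\dist(X,\mathcal K)\to0$. Let $w$ be a $C^1$ map on a closed rectangle with $\nabla w\in U_1$. Then there is a Lipschitz map $\tilde w$ with the same boundary values such that $\nabla\tilde w\in\mathcal K$ almost everywhere.}
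\medskip

We apply it to maps $w=(u,v)$ with values in $\C^2$. We identify the real $4\times2$ matrix $X=\nabla w$ with the pair of vectors
\[
E=(\partial_1u,\partial_2u),\qquad J=(\partial_2v,-\partial_1v).
\]
Then \eqref{CR} means $J=\gamma E$. We call $X$ {\it admissible} if, after some rotation of the coordinates, $J_1\bar E_1\in\Sigma$ and $J_2\bar E_2\in\Sigma$. The admissible matrices form an open set, invariant under multiplication by nonzero complex numbers. It contains $X$ in each of the following cases.
\begin{itemize}
\item[(a)] $E$ and $J$ are real and $J\cdot E>0$. Indeed, a suitable rotation makes $J_1E_1=J_2E_2$.
\item[(b)] $E\ne0$ and $J_i=c_iE_i$ with $c_1,c_2\in\Sigma$. This is clear if $E_1E_2\ne0$. Otherwise $J=cE$ with $c\in\Sigma$, and we rotate by $\pi/4$.
\end{itemize}

\begin{lemma}
\label{scalar}
Let $w$ be a $C^1$ map on a closed rectangle with $\nabla w$ admissible at every point. Then there is a Lipschitz map with the same boundary values that satisfies \eqref{CR} for a measurable $\gamma$ with finitely many values, all in $\Sigma$.
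\end{lemma}
\proof
Let $\mathcal O\subset\C^2$ be the interior of the convex hull of $\{(1/\gamma,\gamma):\gamma\in\Sigma\}$. For $g>0$ and $a,b\in\Sigma$, we have
\[
(1-2\eps)(1/g,g)+\eps(a/\eps,\eps/a)+\eps(\eps/b,b/\eps)\to(1/g+a,\,g+b)
\]
as $\eps\to0$. Hence the open set $(1/g+\Sigma)\times(g+\Sigma)$ lies in $\mathcal O$. Given $a,b\in\Sigma$, choose $m>0$ with $a-m,b-m\in\Sigma$. Taking $g=\mu m$, we find that
\begin{equation}
\label{hull}
(\lambda a,\mu b)\in\mathcal O\quad\text{if}\quad\lambda,\mu>0,\ \ \lambda\mu\ge m^{-2}.
\end{equation}

Let $X_0$ be admissible, and use the corresponding rotated coordinates. Put $c(X)=(E_1/J_1,J_2/E_2)$, so $c(X_0)\in\Sigma\times\Sigma$. The entries $J_1,E_2$ make up the second column of $X$. When they are fixed, $c$ is a linear isomorphism in the first column. Define $X_+$ by multiplying the entries $J_1,E_2$ of $X_0$ by $\eps,2-\eps$ respectively, and define $X_-$ using the factors $2-\eps,\eps$. Then $X_0$ is the midpoint of $X_\pm$, and $X_+-X_-$ has rank one. By \eqref{hull}, $c(X_\pm)\in\mathcal O$ for small $\eps$.

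Choose a finite set $Z$ of points $(1/\gamma,\gamma)$, $\gamma\in\Sigma$, such that the interior $\mathcal O_0$ of its convex hull contains $c(X_\pm)$. Choose $M$ so large that $X_\pm$ belong to
\[
U_2=\{X:\ M^{-1}<|J_1|,|E_2|<M,\ c(X)\in\mathcal O_0\}.
\]
Put $U_1=U_2^{lc}$, and for $i\ge3$ put $U_i=\{X\in U_2:\dist(c(X),Z)<1/i\}$. Let $\mathcal K$ be the set of $X$ with $M^{-1}\le|J_1|,|E_2|\le M$ and $c(X)\in Z$.

Every point of $\mathcal O_0$ is a convex combination of points of $\mathcal O_0$ arbitrarily close to $Z$. Distinct matrices with the same second column differ by a matrix of rank one. Hence $U_2\subset U_i^{lc}$ for all $i$, and the sets $U_i$ satisfy the hypotheses of the theorem quoted above. The set $U_1$ is a neighborhood of $X_0$, and on $\mathcal K$ we have $J=\gamma E$ for one of finitely many $\gamma\in\Sigma$.

By compactness, we can divide the rectangle into finitely many smaller ones, on each of which $\nabla w$ stays in one such neighborhood. We apply the theorem on each of them.
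$\blacksquare$
\medskip

To keep $\arg\gamma$ small, we need a medium in which the first two modes decay at almost the same rate. A double well has this property.

\begin{lemma}
\label{well}
There are smooth positive functions $p$ on $[0,\pi]$ for which the first two eigenvalues $\lambda_1^2<\lambda_2^2$ of the problem
\[
-(V'/p)'=\lambda^2V,\qquad V(0)=V(\pi)=0,
\]
are arbitrarily close to 1.
\end{lemma}
\proof
Let $p=1$ outside $I=(\pi/2-\eta,\pi/2+\eta)$, and let $\int_Ip=\eta^{-1/2}$. Put $\omega=\pi/(\pi-2\eta)$ and $\mathcal E=\int_0^\pi V'^2/p$. The integral of $V^2$ outside $I$ is at most $\omega^{-2}\mathcal E$, and $\sup V^2\le(\pi+\eta^{-1/2})\mathcal E$. Hence $\lambda_1^{-2}\le\omega^{-2}+O(\eta^{1/2})$.

Next consider the two-dimensional space of functions equal to $a\sin\omega x$ to the left of $I$ and to $b\sin\omega(\pi-x)$ to the right of $I$, with $V'=(b-a)\eta^{1/2}p$ on $I$. The part of $\mathcal E$ coming from $I$ is $(b-a)^2\eta^{1/2}$. By the min-max principle, $\lambda_2^2\le\omega^2+O(\eta^{1/2})$. Let $\eta\to0$.
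$\blacksquare$
\medskip

\noindent
{\bf Proof of Theorem \ref{Dipole}.}
We first work in coordinates $(x,t)$, $0\le x\le\pi$. By a {\it profile} we mean a smooth map $W=(U,V):[0,\pi]\to\C^2$ with $V(0)=V(\pi)=0$ such that the gradient of $e^{-t}W(x)$ is admissible. At $t=0$ this gradient is
\[
E=(U',-U),\qquad J=(-V,-V').
\]
We shall join $(\cos x,\sin x)$ to $i(\cos2x,\sin2x)$ by three smooth paths of profiles.

Let $V_1,V_2$ be the eigenfunctions in Lemma \ref{well}, with $V_j'(0)>0$. Put $U_j=V_j'/(\lambda_jp)$, so $U_j'=-\lambda_jV_j$, and put $W_j=(U_j,V_j)$. Write $U_j+iV_j=\rho_je^{i\phi_j}$ with $\phi_j(0)=0$. Then $\phi_j'>0$, because $U_jV_j'-V_jU_j'=\lambda_j(pU_j^2+V_j^2)$. Since $V_j$ has $j-1$ interior zeros, $\phi_j(\pi)=j\pi$. Define real $U,V$ by
\[
U+iV=\rho_j^s\exp\bigl(i(1-s)jx+is\phi_j\bigr),\qquad0\le s\le1.
\]
Then $J\cdot E=UV'-VU'>0$. By (a), this is a path of profiles from $(\cos jx,\sin jx)$ to $W_j$. The first path is the one for $j=1$. The third is the one for $j=2$, reversed and multiplied by $i$.

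The second path is $W=aW_1+ibW_2$, where $a=\cos s$, $b=\sin s$, $0\le s\le\pi/2$. Along it,
\begin{align*}
-E_1&=\lambda_1aV_1+i\lambda_2bV_2,& -J_1&=aV_1+ibV_2,\\
-E_2&=aU_1+ibU_2,& -J_2&=p\,(\lambda_1aU_1+i\lambda_2bU_2).
\end{align*}
We have $E\ne0$, since $W_1$ and $W_2$ never vanish. If $\lambda_2/\lambda_1$ is close enough to 1, then $(\xi+i\eta)/(\lambda_1\xi+i\lambda_2\eta)\in\Sigma$ for all real $(\xi,\eta)\ne0$. So (b) applies.

Let $W(x,s)$, $0\le s\le1$, be the concatenation of the three paths. Put $w=e^{-t}W(x,t/T)$ for $0\le t\le T$. Then $e^t\nabla w$ is within $O(1/T)$ of a fixed compact set of admissible matrices. Hence $\nabla w$ is admissible for large $T$. Apply Lemma \ref{scalar} on the three corresponding rectangles. Then extend $u$ and $\gamma$ as even, and $v$ as an odd, $2\pi$-periodic function of $x$. We obtain a Lipschitz solution $w$ of \eqref{CR} in $0\le t\le T$ with
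\[
w(x,0)=(\cos x,\sin x),\qquad w(x,T)=\lambda(\cos2x,\sin2x),\qquad\lambda=ie^{-T}.
\]
We may assume $2|\lambda|<1$.

Let $t_j=2T(1-2^{-j})$. For $t_j\le t\le t_{j+1}$ define
\[
w(x,t)=\lambda^jw(2^jx,2^j(t-t_j)),\qquad\gamma(x,t)=\gamma(2^jx,2^j(t-t_j)).
\]
Put $w=e^{-t}(\cos x,\sin x)$ for $t\le0$ and $w=0$ for $t\ge2T$, with $\gamma=1$ in both regions. Then $w$ is locally Lipschitz and satisfies \eqref{CR} almost everywhere, so $u$ solves \eqref{cond}. This equation is invariant under conformal and anticonformal maps. The substitution $z=e^{t+ix}$ gives the theorem with $R_*=e^{2T}$.
$\blacksquare$

\section{The inverse problem}

\begin{thm}
\label{Main}
Let $\Omega\subset\C$ be a bounded Lipschitz domain, and let $0<\theta<\pi/2$. There are a conductivity $\gamma$ and a continuous function $w\not\equiv0$ with compact support in $\Omega$ such that, for all small $\eps\in\C$, the conductivities
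\[
\gamma_\eps=(1+\eps w)^2\gamma
\]
equal 1 near $\partial\Omega$, satisfy $|\arg\gamma_\eps|<\theta$, and have the same Dirichlet-to-Neumann map.
\end{thm}

These conductivities are pairwise distinct. If $\theta<\pi/4$, then multiplying them by $e^{i\theta}$ gives examples with positive real and imaginary parts, as the physical model requires. The ratio $\sup|\gamma|/\inf|\gamma|$ depends on $\theta$.

The plan is to make every solution constant on a Cantor set. We begin by correcting a field that is close to a dipole.

\begin{lemma}
\label{round}
There is $\eps_0>0$ with the following property. Let $u$ be an even complex harmonic function in $|z|>1$ that vanishes at infinity, with $|u-\Re(1/z)|\le\eps_0$. Then there are an even conductivity $\beta$ and a solution $\tilde u$ of $\div(\beta\nabla\tilde u)=0$ in $|z|>1$ such that
\[
\tilde u=u\ \text{ for }|z|\le2,\qquad\tilde u=\Re(1/z)\ \text{ for }|z|\ge3.
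\]
Here $\beta=1$ outside $2<|z|<3$, and $\|\beta-1\|_{C^{1/2}}\le\frac12\sin\theta$.
\end{lemma}
\proof
Use the variable $y=y_1+iy_2=1/z$. Then $u$ is harmonic in the unit disc. Its conjugate $v$, with $v(0)=0$, is odd in $y_2$. Let $\mathcal A=\{1/3<|y|<1/2\}$. Let $\chi$ be a smooth radial function equal to 0 near $|y|\le1/3$ and to 1 near $|y|\ge1/2$. Put
\[
u_0=y_1+\chi(u-y_1),\qquad v_0=y_2+\chi(v-y_2).
\]
Then $\nabla u_0\cdot\nabla v_0$ has compact support in $\mathcal A$. It and the functions $u_0-y_1$, $v_0-y_2$ are $O(\eps_0)$ in $C^2(\bar{\mathcal A})$.

We seek $\tilde u=u_0+f$ and $\tilde v=v_0+g$ with $\nabla\tilde u\cdot\nabla\tilde v=0$, where $f,g\in W_0^{2,4}(\mathcal A)$, $f$ is even, and $g$ is odd. The equation is
\[
-(\partial_1g+\partial_2f)=\nabla u_0\cdot\nabla v_0+\nabla(u_0-y_1)\cdot\nabla g+\nabla f\cdot\nabla(v_0-y_2)+\nabla f\cdot\nabla g.
\]
The right side belongs to the algebra $W_0^{1,4}(\mathcal A)$. It is odd, so its integral is zero. By Bogovski\u\i's theorem (\cite{G}, Section III.3), the divergence has a bounded linear right inverse from the functions in $W_0^{1,4}(\mathcal A)$ with integral zero to the vector fields in $W_0^{2,4}(\mathcal A)$. For odd data we may replace the first component by its odd part and the second by its even part. The contraction principle now gives a solution $(f,g)$ of norm $O(\eps_0)$.

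Put $\beta=\partial_2\tilde v/\partial_1\tilde u$ in $\mathcal A$ and $\beta=1$ elsewhere. Then $\nabla\tilde u\cdot\nabla\tilde v=0$ gives $\partial_1\tilde v=-\beta\,\partial_2\tilde u$, so \eqref{CR} holds. Finally, $\beta$ is even, and $\beta-1$ is $O(\eps_0)$ in $W_0^{1,4}(\mathcal A)\subset C^{1/2}$.
$\blacksquare$
\medskip

Let $\Gamma\subset\Sigma$ be the compact set consisting of the values of $\gamma_*$ and the disc $|\gamma-1|\le\frac12\sin\theta$. We recall two standard estimates for conductivities with values in $\Gamma$. Choose $\sigma>0$ with $\max_\Gamma|1-\sigma\gamma|<1$. The projection $\Pi=\nabla\Delta^{-1}\div$ has norm 1 in $L^2(\C)$, and its norm in $L^q(\C)$ tends to 1 as $q\to2$. So for $q$ near 2 and $Y\in L^2\cap L^q$, the Neumann series solves
\[
X=\Pi((1-\sigma\gamma)X)-\sigma\Pi Y
\]
in $L^2\cap L^q$. The solution is a gradient, and
\begin{equation}
\label{Lq}
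\div(\gamma X+Y)=0,\qquad\|X\|_q\le C\|Y\|_q.
\end{equation}
The range of $q$ and the constant depend only on $\Gamma$. Localizing gives Meyers' estimate \cite{Me}: for $q>2$ near 2 and discs $B'\Subset B$, if $\div(\gamma\nabla u)=\div Y$ in $B$, then
\begin{equation}
\label{Meyers}
\|u\|_{W^{1,q}(B')}\le C\bigl(\|u\|_{W^{1,2}(B)}+\|Y\|_{L^q(B)}\bigr).
\end{equation}
In particular, solutions of \eqref{cond} satisfy uniform local H\"older estimates.

Put $R=4R_*+1$ and $B=\{|z|<R\}$. For small $s,r>0$ with $2rR<s$, let
\[
\phi_\pm(z)=\pm s+rz,\qquad D_\pm=\phi_\pm(B).
\]

\begin{lemma}
\label{pair}
One can choose $s$ and $r$ so that the following holds. Let $p\in B$ be real, and let $p_\pm=\phi_\pm(p)$. Let $\gamma$ be an even conductivity with values in $\Gamma$, equal to 1 near $p_\pm$ and outside $D_+\cup D_-$. Then there is $\beta$ as in Lemma \ref{round} such that, for the conductivity
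\[
\gamma'(z)=\gamma(z)\beta(z)\gamma_*(z/4),
\]
every solution $u\in W^{1,2}(B)$ satisfies $u(p_+)=u(p_-)$.
\end{lemma}
\proof
The three factors differ from 1 on disjoint sets, so $\gamma'$ takes values in $\Gamma$. Put
\[
w_0=-\frac1{2s}\log\frac{|z-p_+|}{|z-p_-|},\qquad Y=(\gamma-1)\nabla w_0.
\]
For $|z|\ge1$ we have $w_0=\Re(1/z)+O(s)$. Fix $q<2$ for which \eqref{Lq} holds. The field $Y$ is bounded and supported in $\bar D_+\cup\bar D_-$. On $D_\pm$ we have $|Y|\le C/(s|z-p_\pm|)$, so
\[
\|Y\|_q\le Cs^{-1}(rR)^{2/q-1}.
\]
Let $X=\nabla w_1$ be the solution in \eqref{Lq}. By symmetry $w_1$ is even. It is harmonic in $|z|>1/2$, and its gradient is in $L^2\cap L^q$. So we can normalize $w_1(\infty)=0$, and then $|w_1|\le C\|Y\|_q$ for $|z|\ge1$. The sum $w=w_0+w_1$ satisfies
\begin{equation}
\label{source}
\div(\gamma\nabla w)=-\frac\pi s(\delta_{p_+}-\delta_{p_-}).
\end{equation}
Choose first $s$ and then $r$ so small that $|w-\Re(1/z)|\le\eps_0$ for $|z|>1$. This choice does not depend on $\gamma$ or $p$.

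Change $w$ in $|z|>2$ by Lemma \ref{round}, and then replace it by $u_*(z/4)/4$ in $|z|>3$. The new function $w$ has compact support in $B$ and satisfies \eqref{source} with $\gamma'$ in place of $\gamma$. It is of class $W^{1,2}$ away from $p_\pm$ and of class $W^{1,1}$ near these points, where $\gamma'=1$ and $u$ is harmonic. Hence each of $u$ and $w$ can serve as a test function for the other, and
\[
0=\int_B\gamma'\nabla u\cdot\nabla w=\frac\pi s\bigl(u(p_+)-u(p_-)\bigr).
\quad\blacksquare
\]

Fix these $s$ and $r$. Let $K$ be the Cantor set on the real axis defined by $K=\phi_+(K)\cup\phi_-(K)$.

\begin{lemma}
\label{Cantor}
There is a conductivity $\gamma$ with values in $\Gamma$, equal to 1 for $|z|>4R_*$, such that every solution $u\in W^{1,2}(B)$ of \eqref{cond} is constant on $K$.
\end{lemma}
\proof
Put $K_0=\{0\}$ and $K_{n+1}=\phi_+(K_n)\cup\phi_-(K_n)$. We construct even conductivities $\gamma^n$ with values in $\Gamma$, equal to 1 near $K_n$ and for $|z|>4R_*$, whose solutions in $W^{1,2}(B)$ are constant on $K_n$.

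Start with $\gamma^0=1$. Given $\gamma^n$, take the conductivity equal to $\gamma^n\circ\phi_\pm^{-1}$ on $D_\pm$ and to 1 elsewhere. Apply Lemma \ref{pair} to it with some $p\in K_n$, and call the result $\gamma^{n+1}$. If $u$ is a solution for $\gamma^{n+1}$, then $u\circ\phi_\pm$ are solutions for $\gamma^n$. Hence $u$ is constant on each of the sets $\phi_\pm(K_n)$, and by Lemma \ref{pair} the two constants agree.

Let $B_0=B\setminus(D_+\cup D_-)$. For $n\ge1$, the restriction of $\gamma^n$ to $B_0$ depends on $n$ only through the factor $\beta$, which is bounded in $C^{1/2}$. The set $B\setminus K$ is covered by the images of $B_0$ under compositions of $j=0,1,2,\dots$ of the maps $\phi_\pm$. On such an image, $\gamma^n$ is a copy of $\gamma^{n-j}|_{B_0}$ for $n>j$. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence of $\gamma^n$ converges almost everywhere. Let $\gamma$ be its limit.

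Let $u\in W^{1,2}(B)$ be a solution for $\gamma$, and let $u_n$ be the solution for $\gamma^n$ with the same boundary values. Along the subsequence,
\[
\|\nabla(u_n-u)\|_2\le C\|(\gamma^n-\gamma)\nabla u\|_2\to0.
\]
By \eqref{Meyers}, $u_n\to u$ locally uniformly. Every point of $K$ is a limit of points of $K_n$, so $u$ is constant on $K$.
$\blacksquare$
\medskip

\noindent
{\bf Proof of Theorem \ref{Main}.}
After a translation and a dilation, we may assume $\bar B\subset\Omega$. Take $\gamma$ from Lemma \ref{Cantor}. Let $\mu_0$ be the self-similar probability measure on $K$, and let $\mu=(\phi_+)_*\mu_0-(\phi_-)_*\mu_0$. This is a nonzero measure on $K$ of total mass zero.

The $|\mu|$-measure of a disc of radius $\rho$ is at most $C\rho^{2\delta}$, where $2\delta=\log2/\log(1/r)$. Hence $\int|z-\zeta|^{-\delta}\,d|\mu|(\zeta)$ is bounded in $z$. We have $\mu=\div Y$, where $Y$ is the gradient of the logarithmic potential of $\mu$. By H\"older's inequality,
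\[
|Y(z)|^q\le C\int|z-\zeta|^{-q+\delta(q-1)}\,d|\mu|(\zeta).
\]
So $Y\in L^q(B)$ for $q>2$ near 2. Let $w\in W_0^{1,2}(B)$ be the solution of $\div(\gamma\nabla w)=\mu$. Then $w\not\equiv0$, and $w\in W^{1,q}_\loc(B)$ by \eqref{Meyers}. By approximation,
\begin{equation}
\label{weak}
\int_B\gamma\nabla w\cdot\nabla\phi=-\int\phi\,d\mu
\end{equation}
for all $\phi\in W_0^{1,2}(B)\cap W^{1,q}_\loc(B)$.

The identity \eqref{weak} also holds if $\phi\in W^{1,2}(B)$ is a solution of \eqref{cond}. Indeed, the left side then vanishes because $w\in W_0^{1,2}(B)$, and the right side vanishes by Lemma \ref{Cantor}. Every function smooth in $\bar B$ is a sum of two functions of these two kinds. Therefore the extension of $w$ by zero satisfies $\div(\gamma\nabla w)=\mu$ in the whole plane. It is harmonic for $|z|>4R_*$ and zero for $|z|>R$, so it vanishes for $|z|>4R_*$. Thus $w$ is continuous and has compact support in $B$.

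Put $h=1+\eps w$ and $\gamma_\eps=h^2\gamma$. For small $\eps$, the values of $\gamma_\eps$ lie in a compact subset of $\Sigma$. Let $u\in W^{1,2}(\Omega)$ be a solution for $\gamma$, and let $c$ be its value on $K$. Define
\[
u_\eps=c+\frac{u-c}{h}.
\]
Since $W^{1,q}_\loc$ is an algebra and $h=1$ outside $B$, we have $u_\eps\in W^{1,2}(\Omega)$. Also
\[
\gamma_\eps\nabla u_\eps=\gamma\bigl(h\nabla u-(u-c)\nabla h\bigr).
\]
For $\phi\in C_0^\infty(\Omega)$ this gives
\begin{align*}
\int\gamma_\eps\nabla u_\eps\cdot\nabla\phi
&=\int\gamma\nabla u\cdot\nabla(h\phi)-\int\gamma\nabla h\cdot\nabla\bigl((u-c)\phi\bigr)\\
&=\eps\int(u-c)\phi\,d\mu=0,
\end{align*}
because $u=c$ on the support of $\mu$. So $u_\eps$ is a solution for $\gamma_\eps$. Outside $B$ we have $u_\eps=u$ and $\gamma_\eps=\gamma=1$. Hence $\Lambda_{\gamma_\eps}=\Lambda_\gamma$.
$\blacksquare$
\medskip

We close with a comment on H\"older coefficients. Let $\gamma$ and $u$ be as in Theorem \ref{Holder}, and let $\Omega$ be a bounded Lipschitz domain in which $u\not\equiv0$. Put $h=1+\eps u$ with $\eps\ne0$ small. The last computation, now with $\mu=0$ and $c=0$, shows that division by $h$ takes solutions for $\gamma$ to solutions for $h^2\gamma$. As in \cite{DKN}, these two conductivities therefore give the same measurements if the data are supported and observed on the part of $\partial\Omega$ inside the open half-plane where $u=0$. So with partial data, uniqueness fails in $C^\alpha$ for every $\alpha<1/2$. The conductivities in Theorem \ref{Main} are discontinuous, and we do not decide whether the full map $\Lambda_\gamma$ determines a H\"older continuous complex conductivity.

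\begin{thebibliography}{DKN}

\bibitem{AM}
G. Alessandrini and R. Magnanini,
{\it Elliptic equations in divergence form, geometric critical points of solutions, and Stekloff eigenfunctions},
SIAM J. Math. Anal. 25 (1994), 1259--1268.

\bibitem{AFS}
K. Astala, D. Faraco, and L. Sz\'ekelyhidi, Jr.,
{\it Convex integration and the $L^p$ theory of elliptic equations},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 1--50.

\bibitem{AP}
K. Astala and L. P\"aiv\"arinta,
{\it Calder\'on's inverse conductivity problem in the plane},
Ann. of Math. (2) 163 (2006), 265--299.

\bibitem{B}
A. L. Bukhgeim,
{\it Recovering a potential from Cauchy data in the two-dimensional case},
J. Inverse Ill-Posed Probl. 16 (2008), 19--33.

\bibitem{C}
A.-P. Calder\'on,
{\it On an inverse boundary value problem},
Seminar on Numerical Analysis and its Applications to Continuum Physics,
Soc. Brasil. Mat., R\'io de Janeiro, 1980, 65--73.

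\bibitem{CP}
A. Coffman and Y. Pan,
{\it Smooth counterexamples to strong unique continuation for a Beltrami system in $\C^2$},
Comm. Partial Differential Equations 37 (2012), 2228--2244.

\bibitem{DKN}
T. Daud\'e, N. Kamran, and F. Nicoleau,
{\it On nonuniqueness for the anisotropic Calder\'on problem with partial data},
Forum Math. Sigma 8 (2020), e7.

\bibitem{FHS}
A. Floer, H. Hofer, and D. Salamon,
{\it Transversality in elliptic Morse theory for the symplectic action},
Duke Math. J. 80 (1995), 251--292.

\bibitem{F}
E. Francini,
{\it Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map},
Inverse Problems 16 (2000), 107--119.

\bibitem{G}
G. P. Galdi,
{\it An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems},
2nd ed., Springer, New York, 2011.

\bibitem{LTV}
E. Lakshtanov, J. Tejero, and B. Vainberg,
{\it Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane},
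SIAM J. Math. Anal. 49 (2017), 3766--3775.

\bibitem{Me}
N. G. Meyers,
{\it An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations},
Ann. Scuola Norm. Sup. Pisa (3) 17 (1963), 189--206.

\bibitem{Mi}
K. Miller,
{\it Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients},
Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{MS}
S. M\"uller and V. \v Sver\'ak,
{\it Convex integration for Lipschitz mappings and counterexamples to regularity},
Ann. of Math. (2) 157 (2003), 715--742.

\bibitem{O}
OpenAI,
{\it Nonuniqueness for bounded measurable scalar conductivities in three dimensions},
preprint, September 2026, github.com/openai/math.

\bibitem{P}
A. Pli\'s,
{\it On non-uniqueness in Cauchy problem for an elliptic second order differential equation},
Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

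\bibitem{R}
J.-P. Rosay,
{\it Uniqueness in rough almost complex structures, and differential inequalities},
Ann. Inst. Fourier 60 (2010), 2261--2273.

\bibitem{T}
A. Tumanov,
{\it Commutators of singular integrals, the Bergman projection, and boundary regularity of elliptic equations in the plane},
arXiv preprint, June 2014.

\end{thebibliography}
\end{document}
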